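\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{{\bf 1}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The Krylov-Safonov theorem for the Zakai equation]
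{The Krylov-Safonov theorem for the Zakai equation
and the optimal regularity of the noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Zakai equation, gradient noise, nondivergence form, measurable
coefficients, H\"older estimate, Harnack inequality, It\^o formula}

\subjclass[2020]{Primary: 60H15; Secondary: 35B65, 35K10, 35R60}


\begin{abstract}
A maximum principle of Aleksandrov type, a H\"older estimate and Harnack's
inequality are proved for stochastic parabolic equations in nondivergence form
with gradient noise. The leading coefficients are adapted and merely
measurable, and the noise coefficients are Lipschitz continuous in space. The
H\"older exponent is deterministic and the H\"older constant has moments of all
orders. The Lipschitz condition is optimal: for every weaker modulus of
continuity there is an equation, arbitrarily close to the heat equation, with a
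bounded solution that develops a jump in finite time.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the continuity, in space and time, of solutions of
the Zakai equation
\begin{equation}\label{eq:zakai}
du = (Au+f)\,dt+\sum_{k\ge 1}(B_ku+g_k)\,dW_k
\end{equation}
when its coefficients are random and rough. The $W_k$ are independent Brownian
motions,
\[
\begin{aligned}
A&=\sum_{i,j=1}^d a_{ij}(t,\omega,x)D_iD_j+\sum_{i=1}^d q_i(t,\omega,x)D_i+r(t,\omega,x),\\
B_k&=\sum_{i=1}^d b_{ik}(t,\omega,x)D_i+c_k(t,\omega,x),
\end{aligned}
\]
the coefficients are bounded and predictable, and the matrix $a-\frac12bb^*$
is uniformly positive definite. In the absence of noise, the theorem of Krylov
and Safonov \cite{KS} states that solutions obey a H\"older estimate, and
nonnegative solutions a Harnack inequality, with no regularity assumption on
$a$. Much of the theory of nonlinear equations rests on this fact, because in a
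nonlinear problem $a$ depends on the unknown solution. For a stochastic
equation this dependence also makes $a$ random. We ask whether the theorem
remains true for \eqref{eq:zakai}.

Da Prato, Iannelli and Tubaro \cite{DPIT} studied equations of this kind in
Hilbert spaces. They conjugated the equation with the group generated by the
noise operator and obtained a problem that can be solved path by path.
Brze\'zniak, van Neerven, Veraar and Weis \cite{BNVW} carried this method over
to UMD spaces. For nonrandom coefficients, with $a,q,r$ of class $C^1$ and
$b,c$ of class $C^2$ in space, and for one Brownian motion, they obtained
solutions with values in $W^{2,p}(\R^d)$ for all $1<p<\infty$.

Random coefficients are admitted in the $L^p$-theory of Krylov \cite{Kry}. There,
solutions in $W^{2,p}(\R^d)$ are constructed when $a$ is uniformly continuous
and $b,c$ are Lipschitz continuous in space. Schauder estimates were proved by
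Du and Liu \cite{DL} and, on domains, by Du \cite{Du}. All of these estimates
depend on the modulus of continuity of $a$.

For measurable $a$, the work known to us concerns equations in divergence
form. H\"older estimates for noise of order zero were obtained in
\cite{HWW,KNP}. For gradient noise, Dareiotis and Gerencs\'er \cite{DG} proved
a weak Harnack inequality and almost sure continuity at each fixed point. The
closest result to ours is due to Agresti, Sauerbrey and Veraar \cite{ASV}. Using
the stochastic flows of Kunita \cite{Kun}, they proved H\"older continuity when
$b$ is of class $C^{3+\delta}$ in space. The exponent in their theorem may
depend on $\omega$, and no moments of the H\"older norm are obtained. They list
the removal of these two restrictions, and of the smoothness of $b$, as open
problems.

We answer the question for the nondivergence equation \eqref{eq:zakai}, and the
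answer has two parts. If $b$ and $c$ are Lipschitz continuous in space, then the
Krylov-Safonov theorem holds for arbitrary measurable $a,q,r$ (Theorem
\ref{thm:main}). For instance, if $f=g=0$, then every strong solution on a
cylinder $Q$ satisfies, on an interior cylinder $Q'$,
\[
\|u\|_{C^\alpha(Q')}\le K\|u\|_{L^1(Q)}\quad\text{almost surely}.
\]
The exponent $\alpha>0$ depends only on the dimension, the parabolicity constant
and the bound for the coefficients. The random variable $K$ does not depend on
$u$ or $A$ and has finite moments of all orders. We also prove Harnack's
inequality and a maximum principle of Aleksandrov type.

If the Lipschitz condition is replaced by any weaker modulus of continuity, the
theorem is false (Theorem \ref{thm:counter}). In every dimension there is an
equation with $q=r=c=0$, with $a$ uniformly close to $\frac12I$, and with $b$
uniformly small and having the prescribed modulus, which has a solution
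satisfying
\[
|u|\le 1,\qquad \lim_{t\uparrow T}u(t,x)=\sgn x_1\quad (x_1\ne0).
\]
In dimensions $d\ge2$ this can even happen with $a\in C^{\gamma_1}$ and
$b\in C^{\gamma_2}$, whenever $\gamma_1+\gamma_2<1$. The estimate also fails
for nonrandom $b$ that does not depend on time (Example \ref{ex:nonlinear}).

Like the results of \cite{ASV,BNVW,DPIT}, the positive result is proved by
reduction to a deterministic problem. The flow of $b$ is not suitable for this:
the transformed equation involves its second derivatives, which need not exist
when $b$ is only Lipschitz. However, the noise is removed by \emph{every}
change of variables $y=\Phi(t,x)$ for which
\begin{equation}\label{eq:idea}
d\Phi=F\,dt+\sum_{k\ge1}(D\Phi)\,b_k\,dW_k,
\end{equation}
whatever the drift $F$ may be. We choose $F$ so that $\Phi$ solves a parabolic
equation, restarted frequently. Then $\Phi$ stays close to the identity in
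$C^1$ and has second derivatives in every $L^p$. Taking solutions of an
auxiliary parabolic equation as coordinates is an idea of Zvonkin \cite{Zv},
who used it to remove the drift of an ordinary stochastic equation. In the
counterexample we write down the solution first and read off the coefficients
afterwards, as in the constructions of Pli\'s \cite{Pl}.

Our results are a priori estimates, as is the deterministic theorem. Strong
solutions need not exist for measurable $a$, even without noise. We make no
claim about equations in which all coefficients are nonrandom and $b$ is not
Lipschitz.

\section{It\^o's formula for a random change of variables}\label{sec:ito}

We work on a probability space $(\Omega,\F,\P)$ with a filtration
$(\F_t)_{t\in[0,T]}$ satisfying the usual conditions, and $(W_k)_{k\ge1}$ is a
sequence of independent Brownian motions for this filtration. For $p\ge2$ and a
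predictable $g$ with paths in $L^2(0,T;L^p(\R^d;\ell^2))$, the integral
$\sum_k\int_0^\cdot g_k\,dW_k$ is a continuous $L^p(\R^d)$-valued process; see
\cite[Section 2]{BNVW}. The same is true on domains.

The open ball of radius $R$ about the origin is denoted by $O_R$. We write
$\lb\cdot,\cdot\rb$ for the Euclidean inner product,
$(u,\varphi)=\int u\varphi\,dx$, and $a:m=\sum_{i,j}a_{ij}m_{ij}$. The gradient
of $u$ is $Du$ and its Hessian is $D^2u$. For vector-valued $\Phi$ we put
$D\Phi=(D_j\Phi_i)_{i,j}$. The norm of $C^1_b$ is $\sup|\chi|+\sup|D\chi|$, where
matrices carry the operator norm. If $\|\chi\|_{C^1_b}\le\frac12$, then
$\Phi(x)=x+\chi(x)$ is a $C^1$-diffeomorphism of $\R^d$ with
$|D\Phi|\le\frac32$ and $|(D\Phi)^{-1}|\le2$.

We say that an adapted process $u$ is \emph{of class $\mathcal I_p$}, with
\emph{drift} $f$ and \emph{noise} $g$, if its paths belong to
$C([0,T];L^p(\R^d))\cap L^p(0,T;W^{2,p}(\R^d))$ and
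\[
u(t)=u(0)+\int_0^tf\,ds+\sum_{k\ge1}\int_0^tg_k\,dW_k ,\qquad t\in[0,T],
\]
where $f$ and $g$ are predictable with paths in $L^p(0,T;L^p(\R^d))$ and
$L^p(0,T;W^{1,p}(\R^d;\ell^2))$, respectively. For $\R^d$-valued processes the
definition is applied to each component.

The next result is an inverse form of the It\^o-Wentzell formula; compare
\cite{ASV,Kun}, where the change of variables is a smoother stochastic flow.

\begin{theorem}\label{thm:ito}
Let $p>2$ and let $u$ be of class $\mathcal I_p$, with drift $f$ and noise $g$.
Let $\chi$ be an $\R^d$-valued process with paths in $C([0,T];C^1_b)$ which is
of class $\mathcal I_m$ for all large $m$, with drift $F$ and noise $G$. Let
$\tau\le T$ be a stopping time such that $\|\chi(t)\|_{C^1_b}\le\frac12$ for
$t\le\tau$. For $t\le\tau$ put
\begin{equation}\label{eq:defs}
\Phi=x+\chi,\quad v=u\circ\Phi^{-1},\quad w=((D\Phi)^{-1})^*Du,\quad
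h_k=g_k-\lb w,G_k\rb ,
\end{equation}
where inversion and composition refer to the space variable. Then for every
$\varphi\in C_c^\infty(\R^d)$, with $J=\varphi(\Phi)\det D\Phi$, almost surely we
have for $t\le\tau$
\begin{equation}\label{eq:ito}
\begin{aligned}
(v(t),\varphi)=(v(0),\varphi)
&+\int_0^t\Big(f-\lb w,F\rb-\frac12\sum_{k}\lb Dw\,(D\Phi)^{-1}G_k,G_k\rb,\ J\Big)\,ds\\
&-\int_0^t\Big(\sum_k\lb Dh_k,(D\Phi)^{-1}G_k\rb,\ J\Big)\,ds
+\sum_k\int_0^t(h_k,J)\,dW_k .
\end{aligned}
\end{equation}
\end{theorem}

By H\"older's inequality, the paths of $w$ and $h$ belong to
$L^{p_1}(0,\tau;W^{1,p_1}_{\rm loc})$ for every $p_1<p$, with values in $\R^d$
and $\ell^2$, respectively. Hence all terms in \eqref{eq:ito} are well defined.
Sobolev spaces of first order are preserved by $C^1$-diffeomorphisms, so the
chain rule gives
\begin{equation}\label{eq:chain}
(Dv)\circ\Phi=w,\qquad (D^2v)\circ\Phi=Dw\,(D\Phi)^{-1}.
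\end{equation}

\begin{proof}
Fix an open ball $O$ containing all points at distance at most $1$ from
$\supp\varphi$, and an integer $l>\frac d2+3$.

{\em Step 1} -- A smooth functional. On the Hilbert space
$E=H^l(O)\times H^l(O;\R^d)$ define
\[
\Lambda(u,\chi)=\int_O u(x)\,\varphi(x+\chi(x))\det(I+D\chi(x))\,dx .
\]
Since $H^l(O)\hookrightarrow C^3(\overline O)$, the function $\Lambda$ is
smooth. In this step $(u,\chi)$ and $(g,G)$ denote fixed elements of $E$ with
$\|\chi\|_{C^1(\overline O)}\le\frac12$. We use the notation \eqref{eq:defs}, with
$h=g-\lb w,G\rb$.

For small $|s|$ the map $\Phi+sG$ is injective on $O$, and by the contraction
principle its range contains $\supp\varphi$. Therefore
$\Lambda(u+sg,\chi+sG)=(v_s,\varphi)$, where $v_s$ is defined by
\[
v_s(\Phi+sG)=u+sg .
\]
By the implicit function theorem, $v_s(y)$ is of class $C^3$ in $(s,y)$.
Differentiating the identity once and twice at $s=0$ gives
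\[
\dot v_0\circ\Phi=h,\qquad
\ddot v_0\circ\Phi=-2\lb (D\dot v_0)\circ\Phi,G\rb-\lb ((D^2v)\circ\Phi)G,G\rb .
\]
The first formula implies
$\lb (D\dot v_0)\circ\Phi,G\rb=\lb Dh,(D\Phi)^{-1}G\rb$. We multiply by
$\varphi$, integrate, and substitute $y=\Phi(x)$. This shows that the first and
second derivatives of $\Lambda$ at $(u,\chi)$ in the direction $(g,G)$ are
\begin{equation}\label{eq:derivatives}
(h,J)\qquad\text{and}\qquad
-\big(2\lb Dh,(D\Phi)^{-1}G\rb+\lb Dw\,(D\Phi)^{-1}G,G\rb,\ J\big).
\end{equation}

{\em Step 2} -- Mollified processes. Let a superscript $\delta$ denote
convolution in space with a standard nonnegative mollifier of radius $\delta$.
Mollification followed by restriction to $O$ is bounded from $L^p(\R^d)$ and
from $L^m(\R^d)$ into $H^l(O)$. Hence $(u^\delta,\chi^\delta)$ is an $E$-valued
It\^o process with drift $(f^\delta,F^\delta)$ and noise $(g^\delta,G^\delta)$.
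Moreover $\|\chi^\delta(t)\|_{C^1_b}\le\frac12$ for $t\le\tau$. We apply It\^o's
formula (see, e.g., \cite[Theorem 2.4]{BNVW}) to
$\Lambda(u^\delta,\chi^\delta)$ and insert \eqref{eq:derivatives}. The result is
\eqref{eq:ito} for the mollified processes. Let $\Phi_\delta$, $w_\delta$,
$h_\delta$, $J_\delta$ be the corresponding quantities.

{\em Step 3} -- Passage to the limit. Almost surely, as $\delta\downarrow0$, the
processes $u^\delta,f^\delta,g^\delta$ and $\chi^\delta,F^\delta,G^\delta$
converge in the path spaces occurring in the definitions of $\mathcal I_p$ and
$\mathcal I_m$. In addition $\chi^\delta\to\chi$ in
$C([0,T];C^1(\overline O))$. It follows that $J_\delta\to J$ and
$(D\Phi_\delta)^{-1}\to(D\Phi)^{-1}$ uniformly on $[0,\tau]\times O$. The latter
convergence also holds in $L^m(0,\tau;W^{1,m}(O))$ for all $m<\infty$.

By H\"older's inequality, $w_\delta\to w$ and $h_\delta\to h$ in
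$L^{p_1}(0,\tau;W^{1,p_1}(O))$ for every $p_1<p$, in particular for $p_1=2$. So
the integrands of the $ds$-integrals converge in $L^1(0,\tau)$, and
$(h_\delta,J_\delta)\to(h,J)$ in $L^2(0,\tau;\ell^2)$. The stochastic integrals
therefore converge uniformly in probability. Finally
$(u^\delta(t),J_\delta(t))\to(u(t),J(t))=(v(t),\varphi)$ for all $t\le\tau$.
\end{proof}

\section{The stochastic equation}\label{sec:eq}

We consider \eqref{eq:zakai} on the cylinder $Q=(0,T)\times O_R$. We write
$b_k=(b_{ik})_{i=1}^d$ and $bb^*=\sum_kb_k\otimes b_k$. The norms $|b|$ and $|c|$
are taken in $\ell^2(\R^d)$ and $\ell^2$. The following hypotheses are
understood to hold for all $(t,\omega)$ and all $x,x'\in O_R$.

\begin{enumerate}
\item[(H1)] The coefficients are measurable with respect to the product of the
predictable and the Borel $\sigma$-algebras, $a$ is symmetric, and
$|a|,|q|,|r|,|b|,|c|\le M$.
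\item[(H2)] There is a constant $\nu>0$ such that $a-\frac12bb^*\ge\nu I$.
\item[(H3)] $|b(t,\omega,x)-b(t,\omega,x')|+|c(t,\omega,x)-c(t,\omega,x')|\le L|x-x'|$.
\end{enumerate}

Let $p>d+1$. The free terms are predictable, $f$ has paths in $L^p(Q)$, and
$g\in L^p(\Omega\times(0,T);W^{1,p}(O_R;\ell^2))$. An adapted process $u$ is a
\emph{strong solution} of \eqref{eq:zakai} on $Q$ if
\begin{enumerate}
\item its paths belong to $C(\overline Q)\cap L^p(0,T;W^{2,p}(O_R))$ almost surely;
\item almost surely, for all $t\in[0,T]$ we have in $L^p(O_R)$
\[
u(t)=u(0)+\int_0^t(Au+f)\,ds+\sum_{k\ge1}\int_0^t(B_ku+g_k)\,dW_k .
\]
\end{enumerate}
No boundary condition is imposed. In this section and the next, $C$ denotes a
constant depending at most on $d,p,\nu,M,L,R,T$, and $C_m$ may depend on $m$ as
well.

We extend $b$ and $c$ to $\R^d$ by composing them with the nearest point
projection onto $\overline{O_R}$ and multiplying by a $1$-Lipschitz cut-off
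function which equals $1$ on $O_R$ and $0$ outside $O_{R+1}$. The extensions are
bounded and Lipschitz continuous, uniformly in $(t,\omega)$. Put
\[
a_0=I+\tfrac12bb^* .
\]
We need the following special case of \cite[Theorems 5.1 and 7.2 and Corollary
5.11]{Kry}.

\begin{proposition}\label{prop:krylov}
Let $m\ge3$ and let $\gamma\in L^m(\Omega\times(0,T);W^{1,m}(\R^d;\ell^2))$ be
predictable. The problem
\begin{equation}\label{eq:aux}
dz=a_0:D^2z\,dt+\sum_{k\ge1}(B_kz+\gamma_k)\,dW_k,\qquad z(0)=0,
\end{equation}
has a unique solution in $L^m(\Omega\times(0,T);W^{2,m}(\R^d))$. It is of class
$\mathcal I_m$, and
\[
\E\|z\|_{L^m(0,T;W^{2,m})}^m+\E\|z\|^m_{C^{1/8}([0,T];W^{1,m})}
\le C_m\,\E\|\gamma\|^m_{L^m(0,T;W^{1,m}(\ell^2))}.
\]
If $m>\max\{8,2d\}$, the space $W^{1,m}$ on the left may be replaced by $C^1_b$.
If $\gamma$ satisfies the assumption for two values of $m$, the two solutions
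agree.
\end{proposition}

The time regularity given in \cite[Theorem 7.2]{Kry} is
$C^{1/8}([0,T];H^{2-2\beta,m})$ for $\frac18+\frac1m<\beta<\frac12$. The two
cases above follow from the Sobolev embedding theorem, the second with
$\beta=\frac14$.

We now construct the coordinates \eqref{eq:idea}. Put
$\e=\min\{\frac12,\frac R8\}$.

\begin{lemma}\label{lem:coord}
Assume {\rm(H1)} and {\rm(H3)}. There exist $\R^d$-valued processes $\chi_N$,
$N=1,2,\dots$, and an integer-valued random variable $\NN\ge1$, constructed from
$b$ alone, with the following properties.
\begin{enumerate}
\item Each $\chi_N$ has paths in $C([0,T];C^1_b)$, vanishes at $t=0$, and is of
class $\mathcal I_m$ for all large $m$. Its noise is $((I+D\chi_N)b_k)_{k\ge1}$.
We denote its drift by $F_N$.
\item $\E\NN^m\le C_m$ for all $m<\infty$.
\item On the event $\{\NN=N\}$ we have $\sup_{t}\|\chi_N(t)\|_{C^1_b}<\e$ and
\[
\|\chi_N\|_{C^{1/8}([0,T];C^1_b)}+\|D^2\chi_N\|_{L^{d+3}(Q)}+\|F_N\|_{L^{d+3}(Q)}\le CN^2 .
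\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $N$. For $j=0,\dots,N$ let $\zeta_j$ be the continuous piecewise linear
function on $[0,T]$ which equals $1$ at $jT/N$ and vanishes at the other
multiples of $T/N$. Then $\sum_j\zeta_j=1$, and $\zeta_j$ is supported in
$[s_j,s_j+2T/N]$, where $s_j=(j-1)^+T/N$. Let $\chi^j$ solve
\[
d\chi^j=a_0:D^2\chi^j\,dt+\sum_{k\ge1}\big((D\chi^j)b_k+\one_{(s_j,T]}b_k\big)\,dW_k,
\qquad\chi^j(0)=0 .
\]
Each component satisfies \eqref{eq:aux} with $c=0$. Since $b$ is Lipschitz and
supported in $\overline{O_{R+1}}$, Proposition \ref{prop:krylov} applies for all
$m\ge3$, with bounds independent of $j$ and $N$. By uniqueness, $\chi^j=0$ on
$[0,s_j]$. The random variable
\[
X_N=\max_{0\le j\le N}\Big(\|\chi^j\|_{C^{1/8}([0,T];C^1_b)}+\|D^2\chi^j\|_{L^{d+3}(Q)}\Big)
\]
therefore satisfies $\E X_N^m\le C_m(N+1)$ for all large $m$.

Define $\chi_N=\sum_j\zeta_j\chi^j$. Because $\sum_j\zeta_j=1$ and $\zeta_j$
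vanishes on $[0,s_j)$, the product rule gives (1), with
\[
F_N=\sum_j\big(\zeta_j\,a_0:D^2\chi^j+\zeta_j'\chi^j\big).
\]
On the support of $\zeta_j$ we have
$\|\chi^j(t)\|_{C^1_b}\le(2T/N)^{1/8}X_N$. Hence
\[
\sup_t\|\chi_N(t)\|_{C^1_b}\le(2T/N)^{1/8}X_N .
\]
Let $\NN$ be the smallest $N$ for which the right-hand side is less than $\e$.
By Chebyshev's inequality, $\P(\NN>N)\le C_mN^{1-m/8}$ for all large $m$, which
proves (2).

At almost every time, at most two of the $\zeta_j$ and two of the $\zeta_j'$ are
nonzero, and $|\zeta_j'|\le N/T$. So each of the three norms in (3) is at most
$CNX_N$. On $\{\NN=N\}$ we have $X_N\le CN^{1/8}$, and (3) follows.
\end{proof}

We put
\[
\chi=\chi_\NN,\quad F=F_\NN,\quad\Phi=x+\chi,\quad
\wt Q=\{(t,\Phi(t,x)):(t,x)\in Q\}.
\]
The map $(t,x)\mapsto(t,\Phi(t,x))$ is a homeomorphism of $[0,T]\times\R^d$, so
$\wt Q$ is a domain. The process $\Phi$ need not be adapted. This causes no
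difficulty, since stochastic calculus will be applied only to the individual
$\chi_N$. Define coefficients on $\wt Q$ by
\begin{equation}\label{eq:newcoeff}
\begin{aligned}
\wt a\circ\Phi&=D\Phi\,(a-\tfrac12bb^*)\,(D\Phi)^*,&\qquad \wt r\circ\Phi&=r,\\
\wt q\circ\Phi&=a:D^2\chi+(D\Phi)q-F,&\qquad \wt f\circ\Phi&=f .
\end{aligned}
\end{equation}
Here $a:D^2\chi$ is the vector with components $a:D^2\chi_i$. By (H1), (H2) and
Lemma \ref{lem:coord},
\begin{equation}\label{eq:bounds}
\tfrac14\nu I\le\wt a\le\tfrac94MI,\qquad \|\wt q\|_{L^{d+3}(\wt Q)}\le C\NN^2 .
\end{equation}
As usual, $W^{1,2}_{s}$ denotes the space of functions $v$ for which $v$,
$\partial_tv$, $Dv$ and $D^2v$ belong to $L^s$.

\begin{theorem}\label{thm:reduction}
Assume {\rm(H1)--(H3)}, let $p>d+1$, and suppose that $c=0$ and $g=0$. If $u$ is
a strong solution of \eqref{eq:zakai} on $Q$, then almost surely
$v=u\circ\Phi^{-1}$ belongs to $W^{1,2}_{d+1}(\wt Q)$, is continuous on the
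closure of $\wt Q$, and satisfies
\begin{equation}\label{eq:det}
\partial_tv=\wt a:D^2v+\lb\wt q,Dv\rb+\wt rv+\wt f
\end{equation}
almost everywhere in $\wt Q$.
\end{theorem}

\begin{proof}
The continuity is clear. Let $\mathscr E$ be a linear extension operator which
is bounded from $W^{j,p}(O_R)$ to $W^{j,p}(\R^d)$ for $j=0,1,2$. By (H3),
$\mathscr Eu$ is of class $\mathcal I_p$, with drift $\mathscr E(Au+f)$ and noise
$(\mathscr E\lb b_k,Du\rb)_{k\ge1}$. For each $N$ we apply Theorem \ref{thm:ito}
to $\mathscr Eu$, to $\chi_N$, and to
\[
\tau_N=T\wedge\inf\{t:\|\chi_N(t)\|_{C^1_b}\ge\e\}.
\]
We let $\varphi$ run through a countable family which contains, for each ball
with rational centre and radius, a uniformly dense set of test functions on that
ball.

We have $G_k=(D\Phi)b_k$ and $Du=(D\Phi)^*w$. Therefore, for $x\in O_R$,
\[
h_k=\lb b_k,Du\rb-\lb w,(D\Phi)b_k\rb=0 .
\]

Almost surely, a continuous local martingale is constant on every interval on
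which its quadratic variation is constant \cite[Proposition IV.1.13]{RY}.
Discard the countably many exceptional sets arising from this fact and from
\eqref{eq:ito}. Fix $\omega$ outside them and take $N=\NN(\omega)$, so that
$\tau_N(\omega)=T$. If $[t_1,t_2]\times\supp\varphi\subseteq\wt Q$, then $J(t)$ is
supported in $O_R$ for $t\in[t_1,t_2]$. The second line of \eqref{eq:ito} is
then constant on $[t_1,t_2]$. Changing variables in the first line and using
\eqref{eq:chain}, we find that the distributional time derivative of $v$ in
$\wt Q$ is the function given by
\begin{equation}\label{eq:timeder}
(\partial_tv)\circ\Phi=Au+f-\lb w,F\rb
-\tfrac12\big(D\Phi\,bb^*(D\Phi)^*\big):(D^2v)\circ\Phi .
\end{equation}
As $w\in L^{p_1}(0,T;W^{1,p_1}(O_R))$ for all $p_1<p$, and $p>d+1$, it follows
that $v\in W^{1,2}_{d+1}(\wt Q)$. Differentiation of $Du=(D\Phi)^*w$ gives
\[
D^2u=(D\Phi)^*\big((D^2v)\circ\Phi\big)D\Phi+\sum_{i=1}^dw_iD^2\chi_i .
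\]
Inserting these expressions for $Du$ and $D^2u$ into \eqref{eq:timeder} yields
\eqref{eq:det}.
\end{proof}

\section{The deterministic problem: Krylov-Safonov estimates}\label{sec:KS}

We recall two results for \eqref{eq:det}. The space dimension is now denoted by
$n$, as both $n=d$ and $n=d+1$ will occur. We assume that $\wt a$ is measurable
and symmetric, with $\kappa I\le\wt a\le\kappa^{-1}I$ for some $\kappa\in(0,1]$.
For a domain $\QQ\subseteq\R^{1+n}$, the parabolic boundary $\partial'\QQ$
consists of the points $(t,y)\in\partial\QQ$ such that none of the cylinders
\[
Q_\rho(t,y)=(t-\rho^2,t)\times(y+O_\rho)
\]
is contained in $\QQ$. We abbreviate $Q_\rho=Q_\rho(0,0)$. H\"older norms on
space-time sets refer to the Euclidean distance.

The first result is the Aleksandrov-Krylov maximum principle; see
\cite[Theorem 7.1]{Lie}.

\begin{proposition}\label{prop:abp}
Let $\QQ\subseteq(0,T)\times O_{R+1}$ be a domain, let
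$\wt q,\wt f\in L^{n+1}(\QQ)$, and let $\wt r\le0$ be bounded. If
$v\in W^{1,2}_{n+1}(\QQ)\cap C(\overline\QQ)$ solves \eqref{eq:det}, then
\[
\sup_\QQ v\le\sup_{\partial'\QQ}v^+
+C(n,\kappa,R,T)\big(1+\|\wt q\|_{L^{n+1}(\QQ)}\big)^{n+1}\|\wt f\|_{L^{n+1}(\QQ)}.
\]
\end{proposition}

The second is the Krylov-Safonov theorem \cite{KS} with an unbounded drift. The
H\"older estimate in this generality goes back to \cite{LU}. We refer to
\cite{KST} for the H\"older estimate, the local maximum principle and Harnack's
inequality with drift in $L^s$, $s>n+2$.

\begin{proposition}\label{prop:ks}
There are $\alpha_0\in(0,1)$ and $C_0\ge1$, depending only on $n$ and $\kappa$,
with the following property. Let $\wt r=0$ and
$\|\wt q\|_{L^{n+3}(Q_2)}\le1$, and let
$v\in W^{1,2}_{n+1}(Q_2)\cap C(\overline{Q_2})$ solve \eqref{eq:det}. Then:
\begin{enumerate}
\item $\|v\|_{C^{\alpha_0}(Q_1)}\le C_0\big(\|v\|_{L^1(Q_2)}+\|\wt f\|_{L^{n+1}(Q_2)}\big)$;
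\item if $v\ge0$ and $\wt f=0$, then
$\sup_{(-3,-2)\times O_1}v\le C_0\inf_{Q_1}v$.
\end{enumerate}
\end{proposition}

We can now state our main theorem.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H3)}, and let $p>d+2$ and $\eta\in(0,T)$. There exist
\begin{itemize}
\item an exponent $\alpha\in(0,1)$ depending only on $d$, $\nu$ and $M$,
\item a random variable $K\ge1$, depending on the equation only through $b$ and
$c$, with $\E K^m\le C(m,\eta,d,p,\nu,M,L,R,T)$ for all $m<\infty$,
\item a random variable $\Gamma\ge0$, depending on the equation only through
$b$, $c$ and $g$, with
$\E\Gamma^p\le C\,\E\|g\|^p_{L^p(0,T;W^{1,p}(O_R;\ell^2))}$,
\end{itemize}
such that every strong solution $u$ of \eqref{eq:zakai} on $Q$ has the following
properties almost surely.
\begin{enumerate}
\item {\rm(Maximum principle)} If $r\le0$ and $c=0$, then
\[
\sup_Qu\le\sup_{\partial'Q}u^++K\big(\|f\|_{L^p(Q)}+\Gamma\big).
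\]
\item {\rm(H\"older estimate)}
\[
\|u\|_{C^\alpha([\eta,T]\times O_{R/2})}\le K\big(\|u\|_{L^1(Q)}+\|f\|_{L^p(Q)}+\Gamma\big).
\]
\item {\rm(Harnack inequality)} If $f=0$ and $g=0$, then on the event that
$u\ge0$ in $Q$ we have
\[
u(s,x')\le e^K u(t,x)
\]
for all $x,x'\in O_{R/2}$ and all $s,t$ with $\eta\le s\le t-\eta$ and $t\le T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Constants may now also depend on $\eta$.

{\em Step 1} -- Reduction to $g=0$. Let $z$ solve \eqref{eq:aux} with $m=p$ and
$\gamma=\mathscr Eg$, where $\mathscr E$ is the extension operator used above.
Put $\alpha_1=\min\{\frac18,\frac2{d+2}\}$ and
\[
\Gamma=\|z\|_{L^p(0,T;W^{2,p}(O_R))}+\|z\|_{C^{\alpha_1}(\overline Q)}.
\]
Since $1-\frac dp>\frac2{d+2}$, Proposition \ref{prop:krylov} and Morrey's
embedding give the stated bound for $\Gamma$. The process $u-z$ is a strong
solution of \eqref{eq:zakai} with $g$ replaced by $0$ and $f$ replaced by
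$f+Az-a_0:D^2z$. The $L^p(Q)$-norm of this function is at most
$\|f\|_{L^p(Q)}+C\Gamma$. It therefore suffices to prove the theorem for $g=0$
and $\Gamma=0$, provided we take $\alpha\le\alpha_1$.

{\em Step 2} -- Proof of (1). We apply Theorem \ref{thm:reduction} and then
Proposition \ref{prop:abp} on $\wt Q$. The points $(T,\Phi(T,x))$ with $x\in O_R$
do not belong to $\partial'\wt Q$, so $\partial'\wt Q$ is contained in the image
of $\partial'Q$. By \eqref{eq:bounds}, assertion (1) holds with
$K=C\NN^{2d+2}$.

{\em Step 3} -- Removal of $r$ and $c$. Put $n=d+1$. On the ball of radius $R$ in
$\R^n$ define $\hat u(t,x,x_n)=e^{x_n}u(t,x)$. Since $D_n\hat u=\hat u$, this is a
strong solution of \eqref{eq:zakai} in dimension $n$, with
\[
\hat a=\begin{pmatrix}a&0\\0&M_1\end{pmatrix},\quad
\hat q=(q,r-M_1),\quad\hat b_k=(b_k,c_k),\quad
\hat r=0,\quad\hat c=0,\quad\hat f=e^{x_n}f .
\]
Choose $M_1=\frac12(\nu+M^2+M^4/\nu)$. For $\hat\xi=(\xi,\xi_n)\in\R^n$ we then
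have
\[
\lb(\hat a-\tfrac12\hat b\hat b^*)\hat\xi,\hat\xi\rb
\ge\nu|\xi|^2-M^2|\xi||\xi_n|+(M_1-\tfrac12M^2)\xi_n^2\ge\tfrac12\nu|\hat\xi|^2 .
\]
Thus (H1)--(H3) hold for the new equation, and the constants in (H1) and (H2)
depend only on $\nu$ and $M$. As $p>n+1$, Theorem \ref{thm:reduction} applies.

From now on $\Phi$, $\NN$, $\wt Q$ and $v=\hat u\circ\Phi^{-1}$ refer to the
equation in dimension $n$. Fix $\omega$. Then $v$ solves \eqref{eq:det} with
$\wt r=0$, with $\kappa$ depending only on $\nu$ and $M$, and with
$\|\wt q\|_{L^{n+3}(\wt Q)}\le C_1\NN^2$, where $C_1\ge1$. Since
$|\chi|\le R/8$, the domain $\wt Q$ contains $(0,T)\times O_{7R/8}$, and the
points $(t,\Phi(t,x,0))$ with $t\in[\eta,T]$ and $|x|<R/2$ lie in
\[
S=[\eta,T]\times\overline{O_{5R/8}}.
\]

{\em Step 4} -- Choice of the scale. Put
\[
\rho_0=\min\Big\{1,\frac R8,\sqrt{\frac\eta6},\frac\eta{6R}\Big\},\qquad
\rho=\rho_0\,(C_1\NN^2)^{-(n+3)} .
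\]
For $(t,y)\in S$ the cylinder $Q_{2\rho}(t,y)$ is contained in $\wt Q$. The
function $(t',y')\mapsto v(t+\rho^2t',y+\rho y')$ solves an equation of the form
\eqref{eq:det} on $Q_2$, with the same $\kappa$. The $L^{n+3}$-norm of its drift
is at most
\[
\rho^{1/(n+3)}C_1\NN^2\le1 .
\]
The $L^{n+1}$-norm of its free term is at most
$\rho^{n/(n+1)}\|\wt f\|_{L^{n+1}(\wt Q)}$. So Proposition \ref{prop:ks} applies.

{\em Step 5} -- Proof of (2). Scaling back, we obtain for $(t,y)\in S$
\[
\|v\|_{C^{\alpha_0}(Q_\rho(t,y))}\le C\rho^{-n-2-2\alpha_0}Y,\qquad
Y=\|u\|_{L^1(Q)}+\|f\|_{L^p(Q)},
\]
and $|v|\le C\rho^{-n-2}Y$ on $S$. Two points of $S$ at distance at most $\rho^2$
lie in the closure of one of these cylinders. For all other pairs we use the
bound for $|v|$. This gives $\|v\|_{C^{\alpha_0}(S)}\le C\rho^{-n-4}Y$.

Now $u(t,x)=v(t,\Phi(t,x,0))$, and by Lemma \ref{lem:coord},
\[
|\Phi(t,x,0)-\Phi(s,x',0)|\le\tfrac32|x-x'|+C\NN^2|t-s|^{1/8}.
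\]
Hence (2) holds with $\alpha=\min\{\alpha_0/8,\alpha_1\}$ and
$K=C\NN^2\rho^{-n-4}$.

{\em Step 6} -- Proof of (3). If $u\ge0$ in $Q$, then $v\ge0$ in $\wt Q$. By
Proposition \ref{prop:ks}(2), for points of $S$ we have
\[
v(t',y')\le C_0v(t,y)\quad\text{whenever}\quad 2\rho^2\le t-t'\le3\rho^2,\ \ |y-y'|\le\rho .
\]
Let $s,t,x,x'$ be as in (3). Divide the segment from $(s,\Phi(s,x',0))$ to
$(t,\Phi(t,x,0))$, which lies in $S$, into $j=\lceil(t-s)/(3\rho^2)\rceil$ equal
parts. Since $t-s\ge\eta\ge6\rho^2$, each part has duration between $2\rho^2$ and
$3\rho^2$. Its length in space is at most $6R\rho^2/\eta\le\rho$. Thus
$u(s,x')\le C_0^{\,j}u(t,x)$ with $j\le T\rho^{-2}$, and (3) holds with
$K=T\rho^{-2}\log C_0$.

Each of the three choices of $K$ is a constant multiple of a power of a random
variable $\NN$ from Lemma \ref{lem:coord}. The maximum of these choices and $1$
has the required moments.
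\end{proof}

\begin{remark}
For $r\le0$ and $c=0$, part (1) applied to the difference of two solutions shows
that a strong solution is determined by its values on $\partial'Q$. Part (2)
applies to the solutions constructed in \cite[Example 5.3]{BNVW} when $p>d+2$ and
$u(0)\in W^{2,p}(\R^d)$. The estimate involves none of the derivatives of
$a,q,r$ used in that construction.
\end{remark}

\begin{remark}\label{rem:nonlinear}
Because $a$ is only required to be predictable, it may depend on the solution.
Thus Theorem \ref{thm:main} covers strong solutions of quasilinear equations
with $a=a(t,x,u,Du)$, under (H1)--(H3). It also covers equations with drift
$H(t,x,D^2u)$, where $H$ is continuously differentiable in the matrix variable,
$H'$ satisfies the conditions imposed on $a$, and $H(\cdot,\cdot,0)\in L^p(Q)$.
To see this, take $a=\int_0^1H'(t,x,sD^2u)\,ds$ and $f=H(t,x,0)$.
\end{remark}

\section{Optimality of the Lipschitz condition}\label{sec:counter}

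By a \emph{modulus} we mean a continuous, concave, nondecreasing function
$\mu:[0,\infty)\to[0,\infty)$ which vanishes only at $0$. For such a function
$\mu(h)/h$ is nonincreasing, and
\begin{equation}\label{eq:modulus}
\mu(\rho)\min\{1,h/\rho\}\le\mu(h),\qquad h,\rho>0 .
\end{equation}
So either $\mu(h)=O(h)$, which is the Lipschitz case, or
$\lim_{h\downarrow0}\mu(h)/h=\infty$. We consider the equation
\begin{equation}\label{eq:hom}
du=a:D^2u\,dt+\sum_{k=1}^d\lb b_k,Du\rb\,dW_k .
\end{equation}

\begin{theorem}\label{thm:counter}
Let $\theta\in(0,\frac14)$, and let one of the following be given:
\begin{enumerate}
\item[(a)] a dimension $d\ge1$ and a modulus $\mu$ with
$\lim_{h\downarrow0}\mu(h)/h=\infty$;
\item[(b)] a dimension $d\ge2$ and exponents $\gamma_1,\gamma_2>0$ with
$\gamma_1+\gamma_2<1$.
\end{enumerate}
Then there exist $T\in(0,1]$, predictable coefficients $a,b$ on $[0,T)\times O_1$,
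and a process $u$ with $|u|\le1$, such that:
\begin{enumerate}
\item $|a-\frac12I|\le\theta$ and $|b|\le\theta$, so that {\rm(H1)} and
{\rm(H2)} hold;
\item in case {\rm(a)}, $|b(t,\omega,x)-b(t,\omega,x')|\le\mu(|x-x'|)$; in case
{\rm(b)}, the spatial H\"older seminorms satisfy $[a]_{C^{\gamma_1}}\le\theta$
and $[b]_{C^{\gamma_2}}\le\theta$, uniformly in $(t,\omega)$;
\item for all $T'<T$ and all finite $p>d+1$, $u$ is a strong solution of
\eqref{eq:hom} on $(0,T')\times O_1$;
\item $\lim_{t\uparrow T}u(t,x)=\sgn x_1$ for all $\omega$ and all $x\in O_1$ with
$x_1\ne0$.
\end{enumerate}
\end{theorem}

The mechanism can be described informally as follows. Noise of amplitude $\beta$
and wavelength $\rho$ puts ripples on the solution, with second derivatives of
order $(\beta/\rho)|Du|$. If $a$ oscillates with amplitude $\kappa$ in phase with
these ripples, then $a:D^2u$ contains a term that acts as a drift of size
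$\kappa\beta/\rho$. When $b$ is not Lipschitz this drift can be made arbitrarily
large, and we direct it towards the plane $x_1=0$.

\begin{proof}
{\em Step 1} -- The profile. We need a periodic function $P$ on $\R^d$ whose
Hessian is bounded and bounded away from zero.

In case (a) let $P(\vartheta)=P_0(\vartheta_1)$, where $P_0$ is a $4$-periodic
$C^1$-function with $P_0'(s)=s$ on $[-1,1]$ and $P_0'(s)=2-s$ on $[1,3]$. We let
$P_0''$ denote the right derivative of $P_0'$, so that $|P_0''|=1$ everywhere.

In case (b) let
\[
P(\vartheta)=\cos\vartheta_1+\cos\vartheta_2+\cos(\vartheta_1+\vartheta_2).
\]
If $D^2P(\vartheta)=0$, then all three cosines vanish. This is impossible, since
$\cos\vartheta_1=\cos\vartheta_2=0$ implies
$|\cos(\vartheta_1+\vartheta_2)|=1$.

In both cases $D^2P:D^2P\ge c_0>0$. In the rest of the proof, $C$ depends only on
$P$ and $d$.

{\em Step 2} -- The solution. Put $\delta(t)=T-t$. Let $\rho$ and $\beta$ be
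positive nonrandom $C^1$-functions on $[0,T)$, to be chosen in Step 4, and put
\[
\kappa=\frac{\rho}{\beta\delta},\qquad \sigma=\rho^2\,\frac{d}{dt}\log(\beta\rho).
\]
We shall arrange that
\begin{equation}\label{eq:param}
\rho\le\delta,\qquad|\dot\rho|+|\sigma|\le4\kappa,\qquad\beta\le\theta_0,\qquad\kappa\le\theta_0,
\end{equation}
where $\theta_0\in(0,1)$ is sufficiently small in terms of $P$, $d$ and $\theta$.
With $W=(W_1,\dots,W_d)$, define
\[
\vartheta=\frac{x}{\rho(t)}+\int_0^t\frac{dW(s)}{\rho(s)},\qquad
y=x_1+\beta\rho\,P(\vartheta),\qquad u=\tanh\frac y\delta .
\]
Below, $P$ and its derivatives are evaluated at $\vartheta$. Clearly $|u|\le1$.
Assertion (4) holds because $|y-x_1|\le C\rho\to0$ and $\delta\to0$.

We have $Dy=e_1+\beta DP$ and $D^2y=(\beta/\rho)D^2P$. With
$\Theta=(1-u^2)\beta/(\rho\delta)$ this gives
\begin{equation}\label{eq:space}
Du=\frac{1-u^2}{\delta}\,Dy,\qquad
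D^2u=\Theta\,\big(D^2P-2\kappa u\,Dy\otimes Dy\big).
\end{equation}
For fixed $x$, It\^o's formula yields
\[
dy=\frac\beta\rho\Big(\frac12\Delta P+\sigma P-\dot\rho\,\lb x,DP\rb\Big)\,dt+\beta\,\lb DP,dW\rb .
\]
In case (a) this is justified because $P_0'$ is absolutely continuous. The values
of $P_0''$ at its jumps play no role, as $\vartheta_1(t,x)$ has a continuous law
for $t>0$. A second application of It\^o's formula gives
\begin{equation}\label{eq:time}
\begin{aligned}
du=\Theta\Big(\frac12\Delta P+\sigma P-\dot\rho\,\lb x,DP\rb+\kappa y-\kappa\beta^2u|DP|^2\Big)\,dt&\\
+\frac{1-u^2}{\delta}\,\beta\,\lb DP,dW\rb&.
\end{aligned}
\end{equation}

{\em Step 3} -- The coefficients. Define
\[
b_k=\frac{\beta D_kP}{1+\beta D_1P}\,e_1,\qquad a=\frac12I+\lambda D^2P,
\]
where
\[
\lambda=\frac{\sigma P-\dot\rho\,\lb x,DP\rb+\kappa\big(y+u|Dy|^2-\beta^2u|DP|^2\big)}
{D^2P:D^2P-2\kappa u\,\lb (D^2P)Dy,Dy\rb}.
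\]
For small $\theta_0$, the denominators in $b_k$ and $\lambda$ are at least
$\frac12$ and $\frac12c_0$, respectively. By \eqref{eq:space},
$\lb b_k,Du\rb$ is the coefficient of $dW_k$ in \eqref{eq:time}. Also
\[
a:D^2u=\Theta\Big(\frac12\Delta P-\kappa u|Dy|^2
+\lambda\big(D^2P:D^2P-2\kappa u\,\lb (D^2P)Dy,Dy\rb\big)\Big),
\]
which by the definition of $\lambda$ is the coefficient of $dt$ in
\eqref{eq:time}. So \eqref{eq:hom} holds for each $x$. The functions $Du$ and
$D^2u$ are bounded on $[0,T']\times\Omega\times O_1$, and (3) follows from the
stochastic Fubini theorem.

By \eqref{eq:param} we have $|a-\frac12I|\le C\kappa$ and $|b|\le C\beta$. This
gives (1) for small $\theta_0$. As $DP$ is Lipschitz,
\begin{equation}\label{eq:bmod}
|b(t,\omega,x)-b(t,\omega,x')|\le C_2\,\beta\min\{1,|x-x'|/\rho\},
\end{equation}
with $C_2$ depending only on $P$ and $d$. In case (b) the function $P$ is smooth
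and $|Du|\le C/\delta\le C/\rho$. Hence $|D\lambda|\le C\kappa/\rho$, and
\begin{equation}\label{eq:amod}
|a(t,\omega,x)-a(t,\omega,x')|\le C\kappa\min\{1,|x-x'|/\rho\}.
\end{equation}

{\em Step 4} -- The parameters. In case (a) take $T=1$. Since $\mu(h)/h$ increases
to $\infty$ as $h\downarrow0$, there is a nondecreasing function
$\rho_*:(0,1]\to(0,\theta_0^2]$ such that
\[
\frac{\mu(h)}{h}\ge\frac{C_2}{\theta_0\delta}\qquad\text{for }0<h\le\rho_*(\delta).
\]
Put
\[
\rho(t)=\int_0^{\delta(t)}\!\!\int_0^s\rho_*(s')\,ds'\,ds,\qquad
\beta=\frac{\rho}{\theta_0\delta}.
\]
Then $\kappa=\theta_0$, $\rho\le\delta\rho_*(\delta)\le\theta_0^2\delta$ and
$|\dot\rho|\le\theta_0^2$. Moreover $\sigma=2\rho\dot\rho+\rho^2/\delta$. So
\eqref{eq:param} holds. Finally $C_2\beta\le\mu(\rho)$, and (2) follows from
\eqref{eq:bmod} and \eqref{eq:modulus}.

In case (b) choose $\gamma_i'>\gamma_i$ with
$\gamma_0:=1-\gamma_1'-\gamma_2'>0$, and put
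\[
\rho=\delta^{1/\gamma_0},\qquad\beta=\rho^{\gamma_2'}.
\]
Then $\kappa=\rho^{\gamma_1'}$, $|\dot\rho|=\kappa\beta/\gamma_0$ and
$|\sigma|\le2\rho|\dot\rho|$. So \eqref{eq:param} holds if $T$ is small. By
\eqref{eq:bmod} and \eqref{eq:amod},
\[
[a]_{C^{\gamma_1}}\le C\rho^{\gamma_1'-\gamma_1},\qquad
[b]_{C^{\gamma_2}}\le C_2\rho^{\gamma_2'-\gamma_2}.
\]
Both bounds are at most $\theta$ if $T$ is small.
\end{proof}

Theorems \ref{thm:main} and \ref{thm:counter} combine to the following
characterization.

\begin{corollary}\label{cor:iff}
Let $d\ge1$ and let $\mu$ be a modulus. Replace the right-hand side of
{\rm(H3)} by $\mu(|x-x'|)$, and allow $\alpha$ and the moment bounds for $K$ to
depend on $\mu$. Then the H\"older estimate of Theorem \ref{thm:main} remains
valid if and only if $\mu(h)=O(h)$ as $h\downarrow0$. The same is true of the
Harnack inequality.
\end{corollary}

\begin{proof}
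If $\mu(h)=O(h)$, then (H3) holds. Otherwise take $u$ from case (a) of Theorem
\ref{thm:counter}, where $T=1$. Consider it on the cylinders
$(t-\frac12,t)\times O_1$ with $t\uparrow1$, and let $\eta=\frac18$.

The H\"older estimate would bound $\E\|u(t)\|_{C^\alpha(O_{1/2})}$ uniformly. By
Fatou's lemma this contradicts (4).

Harnack's inequality for the nonnegative solution $1+u$ would imply that the
random variables
\[
\frac{1+u(t-\frac14,\frac14e_1)}{1+u(t,-\frac14e_1)}
\]
are bounded in probability. But as $t\uparrow1$ the numerator has a positive
limit and the denominator tends to $0$.
\end{proof}

\begin{remark}
If $a\in C^{\gamma_1}$ and $b\in C^{\gamma_2}$ with
$\gamma_1,\gamma_2\in(0,1)$ and $\gamma_1+\gamma_2>1$, then
\cite[Theorem 5.1]{Kry} solves the Cauchy problem for \eqref{eq:hom} in
$H^{1+\gamma,p}(\R^d)$ for $1-\gamma_1<\gamma<\gamma_2$ and $p\ge2$. For large $p$
the solutions are H\"older continuous. Case (b) of Theorem \ref{thm:counter} shows
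that, for $d\ge2$, the threshold $\gamma_1+\gamma_2=1$ cannot be lowered, even if
one only asks for an interior modulus of continuity.
\end{remark}

\section{Nonrandom noise coefficients}

In the preceding construction both $a$ and $b$ are random. We finally show that
the H\"older estimate also fails when $b$ is a given function of $x$ and the
randomness of $a$ is produced by a nonlinearity. An analogous degeneracy is known
for control problems in which the controller can react to a Brownian path; see
\cite{DFG}.

\begin{example}\label{ex:nonlinear}
Let $\mu$ be a modulus with $\lim_{h\downarrow0}\mu(h)/h=\infty$. Fix an even
function $\zeta\in C_c^\infty(\R)$ with $0\le\zeta\le1$ and $\zeta=1$ on
$[-2,2]$. Fix an odd function $u_0\in C_c^\infty(\R)$ with $|u_0|\le1$ and $u_0=1$
on $[1,2]$. Put
\[
b_n(x)=\beta_n\zeta(x)\cos nx,\qquad
\beta_n=\frac{\mu(1/n)}{2+\|\zeta'\|_\infty}.
\]
By \eqref{eq:modulus}, each $b_n$ has modulus of continuity $\mu$. Moreover
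$\beta_n\to0$ and $n\beta_n\to\infty$. We consider the problem
\begin{equation}\label{eq:nonlinear}
\begin{aligned}
du&=\big(u_{xx}+\theta\sgn(x)\,|u_{xx}|\big)\,dt+b_n(x)\,u_x\,dW_1,\qquad x\in\R,\\
u(0)&=u_0 .
\end{aligned}
\end{equation}
There is a $T>0$ such that the following holds for all sufficiently small
$\theta>0$. For large $n$, the problem \eqref{eq:nonlinear} has a solution $u_n$
on $[0,T]$ with $|u_n|\le1$, and for every $\eta\in(0,1)$,
\begin{equation}\label{eq:osc}
\liminf_{n\to\infty}\ \E\sup_{T/2\le t\le T}\ \osc_{|x|<\eta}u_n(t,x)\ge1 .
\end{equation}
\end{example}

Each $u_n$ solves the linear equation \eqref{eq:hom} with
$a=1+\theta\sgn(x)\sgn(\partial_x^2u_n)$. So these solutions have no common modulus
of continuity in probability, although $b_n\to0$ uniformly.

\begin{proof}
Fix a smooth probability density $\varphi_1$ with compact support in $(1,2)$, and
put $T=1/(2\|\varphi_1''\|_{L^1})$.

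{\em Step 1} -- Existence. The map $u\mapsto\theta\sgn(x)|u_{xx}|$ is Lipschitz
from $W^{2,4}(\R)$ to $L^4(\R)$ with constant at most $\theta$. By interpolation,
\[
\|b_nu_x\|_{W^{1,4}}\le C\beta_n\|u\|_{W^{2,4}}+C_n\|u\|_{L^4},
\]
with $C$ independent of $n$. The stochastic heat equation with such Lipschitz
perturbations is well posed as soon as the leading constants, here $\theta$ and
$C\beta_n$, are small \cite[Theorem 4.5]{NVW}. For small $\theta$ and large $n$ we
thus obtain a solution
\[
u=u_n\in L^4\big(\Omega;L^4(0,T;W^{2,4}(\R))\cap C([0,T];B^{3/2}_{4,4}(\R))\big).
\]
Almost surely it is continuous and tends to $0$ as $|x|\to\infty$, uniformly in
$t$. We apply Theorem \ref{thm:main}(1) to $\pm u$ on $(0,T)\times O_R$ and let
$R\to\infty$. This gives $|u|\le1$.

{\em Step 2} -- A bound for second derivatives. For
$0\le\varphi\in C_c^\infty(0,2)$ we have
\begin{equation}\label{eq:mean}
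\E(u(t),\varphi)=(u_0,\varphi)+\int_0^t\E(u,\varphi'')\,ds+\theta\int_0^t\E(|u_{xx}|,\varphi)\,ds .
\end{equation}
Taking $\varphi=\varphi_1$ shows that
\begin{equation}\label{eq:half}
\E(u(t),\varphi_1)\ge\tfrac12,\qquad t\in[0,T].
\end{equation}
Next let $\psi\in C_c^\infty(0,2)$. Choose a compact interval $I\subseteq(0,2)$
containing $\supp\psi$, and put $Y(t)=\|u(t)\|_{W^{2,1}(I)}$. From now on, $C$
denotes constants independent of $n$. We use \eqref{eq:mean} with
$\varphi\ge\one_I$, the bound $|u|\le1$, and interpolation for $u_x$. This gives
\[
\E\int_0^TY\,dt\le C .
\]

{\em Step 3} -- The solution becomes flat on $(0,2)$. Put $Z=(u,\psi\cos nx)$.
Then $|Z|\le C$, and two integrations by parts give $|Z|\le Cn^{-2}Y$. By
\eqref{eq:nonlinear},
\[
dZ=V\,dt+\beta_nS\,dW_1,\qquad|V|\le CY,\qquad S=(u_x,\psi\cos^2nx).
\]
Writing $\cos^2nx=\frac12+\frac12\cos2nx$ and integrating by parts, we find
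\begin{equation}\label{eq:S}
\big|S+\tfrac12(u,\psi')\big|\le CY/n .
\end{equation}
Let $h=\beta_n/n$. The function $z\mapsto(z^2+h^2)^{1/2}$ is convex and
$1$-Lipschitz, and its second derivative is at least $1/(3h)$ on $[-h,h]$. It\^o's
formula for this function of $Z$ gives
\[
\E\int_0^TS^2\one_{\{|Z|\le h\}}\,dt\le\frac{Ch}{\beta_n^2}=\frac C{n\beta_n}.
\]
By Chebyshev's inequality,
\[
\E\int_0^T\one_{\{|Z|>h\}}\,dt\le\frac C{n^2h}=\frac C{n\beta_n}.
\]
Hence $S\to0$ in measure on $\Omega\times(0,T)$ as $n\to\infty$. By \eqref{eq:S}
and the bound $|u_n|\le1$, it follows that $(u_n,\psi')\to0$ in
$L^1(\Omega\times(0,T))$.

{\em Step 4} -- Conclusion. Let $\varphi_\eta$ be a smooth probability density
with compact support in $(0,\eta)$. Then $\varphi_1-\varphi_\eta=\psi'$ for some
$\psi\in C_c^\infty(0,2)$. Step 3 and \eqref{eq:half} give
\[
\liminf_{n\to\infty}\ \frac2T\int_{T/2}^T\E(u_n(t),\varphi_\eta)\,dt\ge\frac12 .
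\]
The process $-u_n(t,-x)$ solves \eqref{eq:nonlinear} with $W_1$ replaced by
$-W_1$, so it satisfies the same inequality. Adding the two inequalities proves
\eqref{eq:osc}.
\end{proof}

\end{document}
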